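\documentclass[]{article}
\usepackage{amssymb, amsmath}
\title{Virtual solvability is not a geometric property\\ of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\newtheorem{rem}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

A property of groups is called geometric if quasi-isometries preserve it.
Virtual nilpotency is geometric \cite{Gr}, and by a recent preprint so is
virtual polycyclicity \cite{OA}. Dyubina \cite{Dy} showed that virtual
solvability and virtual torsion-freeness are not. Her examples have no finite
presentation, and Farb and Mosher \cite[\S2]{FM} asked whether the class of
finitely presented solvable groups is quasi-isometrically rigid. Cornulier
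\cite{Co} found finitely presented examples for torsion, using permutational
wreath products. To treat solvability in that way one needs a solvable group
with a subgroup of infinite index and finitely many double cosets. We know of
no such group in the literature.

Here we construct a finitely presented solvable group acting $2$-transitively
on an infinite set (Lemma 7). We deduce that both counterexamples of \cite{Dy}
have finitely presented analogues (Proposition 1). This answers the question of
Farb and Mosher in the negative.

The group acts by semilinear affine maps on a field. Lemmas 2--4 derive a
computable family of linear relations from finitely many relations, given a
commuting copy of a fixed group $P$. They adapt Kharlampovich's simulation of
machines in solvable groups \cite{Kh}, \cite{KMS}. Lemmas 5 and 6 provide the
commuting copies, by combining contraction with an ascending HNN extension as in
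\cite{Gri}. Recovering a countable set from one generic element is an idea that
goes back to Hall \cite{Ha}.

All actions are on the left, and ${}^gx=gxg^{-1}$. Word length is denoted by
$|g|$. The letter $C$ stands for constants that may change from line to line.

\medskip\noindent{\bf Definition.}
If $Q$ acts on a set $X$, the {\it permutational wreath product} $B\wr_XQ$ is
the group $(\bigoplus_XB)\rtimes Q$.

\medskip
The first lemma combines the arguments of \cite{Co} and \cite{Dy}.

\begin{lemma}
Let a finitely presented group $Q$ act $2$-transitively on $X$ with finitely
generated stabilizers, and let $B$ be finite. Then $B\wr_XQ$ is finitely
presented, and it has a Cayley graph that depends on $B$ only through $|B|$.
\end{lemma}
{\bf Proof.}
Fix $x\in X$ and $g\notin Q_x$. In $Q*B$ require $B$ to commute with $Q_x$ and
with ${}^gB$. The conjugates of $B$ are then indexed by $X$, and they commute by
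$2$-transitivity. This presents $B\wr_XQ$. Take as generators those of $Q$ and
the nontrivial elements of the copy of $B$ at $x$. An edge at $(f,q)$ either
multiplies $q$ by a generator or replaces $f(qx)$ by any other value.
\hfill$\square$

\medskip\noindent{\bf Definition.}
Let $R=\Z[x,x^{-1},(1+x)^{-1}]$ and $S=\langle x,1+x\rangle\le R^*$.
{\it Baumslag's group} $\B$ consists of the matrices
$\left(\begin{smallmatrix}s&0\\ r&1\end{smallmatrix}\right)$ with $s\in S$,
$r\in R$. It is generated by the diagonal subgroup $S$ and the matrix $b$ with
$s=r=1$. Let $\B'$ be a second copy. Then $\B\times\B'$ acts on
$$U=R^2\otimes_RR^2=R[\eps,\eps']/(\eps^2,\eps'^2).$$
Explicitly, $b$ multiplies by $1+\eps$, while $s\in S$ multiplies $R+R\eps'$ by
$s$ and fixes $\eps U$. The action of $\B'$ is symmetric. Let $P=P_1\times P_2$
with $P_i=\B\times\B'$, and let $\U=U\otimes_\Z U$. This is a cyclic $P$-module,
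generated by $1$.

\medskip
The group $\B\cong R\rtimes S$ is finitely presented \cite{Ba}. So is
$R^2\rtimes S$, because for a finitely generated module $M$ the finite
presentability of $M\rtimes S$ depends only on the annihilator of $M$ \cite{BS}.

\begin{lemma}
For every $k$ the group $\U^k\rtimes P$ is finitely presented.
\end{lemma}
{\bf Proof.}
First consider $U^2\rtimes(\B\times\B')$. Take two generators. Below, $u$ and
$\tilde u$ denote any of them, possibly the same one. Put $w={}^bu\,u^{-1}$ and
$w'={}^{b'}u\,u^{-1}$. Impose finitely many relations saying that:
\begin{itemize}
\item the $S$-conjugates of the generators generate a quotient of $R^2$;
\item ${}^su={}^{s'}u$ for $s\in S$, where $s'\in S'$ is the copy of $s$;
\item $\B$ fixes $w$, and $\B'$ fixes $w'$;
\item $[u,\tilde w']=[w,\tilde u]=[w,\tilde w']=1$.
\end{itemize}
We have ${}^{bs}u={}^{s'}w\,{}^su$. Hence the elements ${}^su$, ${}^{s'}w$
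generate a $\B$-invariant subgroup. Likewise the elements ${}^s\tilde u$,
${}^s\tilde w'$ generate a $\B'$-invariant subgroup. These two subgroups
commute. Indeed, a pair of their generators either is covered by the first item,
or is moved by $S\times S'$ to a pair in the last item. So ${}^gu$ commutes with
${}^{g'}\tilde u$ for $g\in\B$, $g'\in\B'$, and the normal closure of the
generators is abelian. In additive notation, the map sending $r$, $r\eps$,
$r\eps'$, $r\eps\eps'$ to $ru$, $(b-1)ru$, $(b'-1)ru$, $(b-1)(b'-1)ru$ commutes
with $S,S',b,b'$. Thus we have presented $U^2\rtimes(\B\times\B')$.

It follows that the retract $U\rtimes P_i$ is finitely presented. It also
follows that there is a finite set $D_i\subset P_i$ with this property: if $u$
and $\tilde u$ satisfy the relations of $U\rtimes P_i$, and
$[u,{}^p\tilde u]=1$ for $p\in D_i$, then the same holds for all $p\in P_i$.

Now take $k$ generators, each satisfying the relations of both $U\rtimes P_1$
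and $U\rtimes P_2$. Impose $[u,{}^{p_1p_2}\tilde u]=1$ for $p_i\in D_i$. Fixing
$p_2\in D_2$, we get this relation for all $p_1$. Fixing $p_1$, we get it for
all $p_2$. So the normal closure is abelian, and it is $\U^k$.
\hfill$\square$

\medskip
Put $y=x(1+x)$, so that $R=\Z[y^{\pm1}]\oplus x\Z[y^{\pm1}]$. We also regard $y$
as an element of $S\le\B$. The operator $E=(b-1)(b'-1)$ acts on $U$ as
multiplication by $\eps\eps'$. Subscripts $1,2$ refer to the two factors of $P$
and of $\U$.

\medskip\noindent{\bf Definition.}
Let $\Theta$ be a finitely generated group with solvable word problem. A
{\it system} consists of finitely many unknown sequences $F_q(n)$, $n\in\Z$,
with values in a $\Theta$-module, and finitely many {\it rules}
$$\sum\nolimits_i\lambda_iF_{q_i}(a_in+b_i)=0\qquad\text{for all }n\in\Z .$$
Here $\lambda_i\in\Z\Theta$, $\lambda_1=1$, $b_i\in\Z$, and the {\it slopes}
$a_i$ are positive integers.

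Take a generator $u_q$ of slope $1$ for each unknown. Take a separate generator
$u_i$ of slope $a_i$ for each term of each rule. Let $I$ be the set of all these
generators. The {\it module of the system} is the $(\Theta\times P)$-module
$\M$ obtained from $\Z\Theta\otimes\U^I$ by imposing
\begin{equation}\label{rel}
(y_2-y_1^a)u=0,\qquad E_2(u_i-u_{q_i})=0,\qquad
E_1\sum\nolimits_i\lambda_iy_1^{b_i}u_i=0
\end{equation}
for each generator $u$ of slope $a$, each term, and each rule respectively.
Put $F_q(n)=E_1E_2y_1^nu_q$. Applying $E_1y_1^n$ to the second relation and
$E_2y_2^n$ to the third, we see that these elements satisfy the rules.

\begin{lemma}
As a $\Theta$-module, $\M=\mathcal Z\oplus\bar\M$. Here $\mathcal Z$ is
generated by the $F_q(n)$ subject only to the rules, and $P$ acts trivially on
it. The group $\bar\M$ is free abelian, with a basis $\Omega\supset I$.
Expansions in these terms are computable. For $p\in P$ and $u\in I$, the
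$\mathcal Z$-component of $pu$ is an integer combination of elements $F_q(n)$
with $|n|\le C|p|$, where $C$ depends only on the slopes.
\end{lemma}
{\bf Proof.}
The module $\Z\Theta\otimes\U^I$ is a direct sum of sixteen layers, indexed by
the monomials in $\eps_1,\eps_1',\eps_2,\eps_2'$. The relators of the first kind
generate all their $R\otimes R$-multiples in every layer. Modulo these, each
layer has the $\Z\Theta$-basis
$$x_1^\alpha x_2^\beta y_1^nu\qquad(\alpha,\beta\in\{0,1\},\ n\in\Z,\ u\in I).$$
Since $P_2$ fixes $\eps_2\eps_2'$, the relators of the second kind contribute
only the elements $x_1^\alpha y_1^n(u_i-u_{q_i})$, in the layers divisible by
$\eps_2\eps_2'$. Those of the third kind contribute only the elements
$\sum_i\lambda_ix_2^\beta y_1^{a_in+b_i}u_i$, in the layers divisible by
$\eps_1\eps_1'$.

These two kinds meet only in the part $\alpha=\beta=0$ of the last layer, and
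that part becomes $\mathcal Z$. Everywhere else, each relator eliminates its
first term, which occurs in no other relator. The $\Theta$-translates of the
remaining basis elements form $\Omega$. Finally, the exponents of $y_1,y_2$ in
$p\cdot1\in\U$ are $O(|p|)$.
\hfill$\square$

\medskip\noindent{\bf Definition.}
Fix a finite symmetric set of {\it letters} in $\Theta$. A {\it script} is an
infinite sequence of instructions acting on a variable $\zeta\in\Z\Theta$,
initially $0$. The instructions are $\zeta\mapsto0$, $\zeta\mapsto\zeta\pm1$,
$\zeta\mapsto g\zeta$ for a letter $g$, and ``mark the current value''. We
require that every word in the letters is at some time computed by
$\zeta\mapsto0$, $\zeta\mapsto\zeta+1$, followed by multiplications. Clearly a
script can mark any given computable sequence in the group ring of the subgroup
generated by the letters.

We shall use systems whose coefficients are integer combinations of $1$ and the
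letters. We add to them finitely many {\it initial conditions}, which prescribe
single values $F_q(n)$. Let $\Theta\times P$ act on a group, not necessarily
abelian. Elements $u$ $(u\in I)$ of this group {\it realize} the system if the
following holds. The $P$-translates of the $u$ and of the $gu$, with $g$ a
letter, generate an abelian group. In it each $u$ generates a quotient of $\U$,
and (\ref{rel}) and the initial conditions are satisfied. By Lemma 2, this
amounts to finitely many relations.

\begin{lemma}
Let a script be computable from a parameter $e\in\mathbb N$. Then one can
compute from $e$ a system with a distinguished unknown $Z$, and initial
conditions of the form $F_q(n)=0$ or $F_q(n)=m$, as follows.
\begin{enumerate}
\item The set $I$ and the slopes do not depend on $e$.
\item For an element $m$ of any $\Theta$-module, the unique solution is
$F_q(n)=\zeta_q(n)m$. The element $\zeta_q(n)\in\Z\Theta$ is computable, is zero
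for $|n|<2^e$, and is supported on words of at most $\log_2|n|$ letters. The
values of $\zeta_Z$ are $0$ and the marked values.
\item In any realization the elements $gm$, for $g$ a word in the letters,
commute with each other, and $F_q(n)=\zeta_q(n)m$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
Take a register machine \cite{Mi} that, on input $e$, passes in order through
transitions labelled by the instructions of the script. It starts in a state
$q_0$, which it never enters again, and it marks by entering a state $q_1$. Code
the registers as exponents of primes, so that the input is $n_0=2^e$. A step
then has the form $(q,n)\to(q',\rho n)$, where $q'$ and $\rho\in\mathbb Q$
depend only on $q$ and on the residue of $n$ modulo a fixed number. This makes
sense for all $n\in\Z$. Using a spare prime, we arrange that $\rho\ge2$.

For each state take a pair of unknowns $(Z_q,M_q)$, and put $Z=Z_{q_1}$. A step
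acts linearly on pairs $(z,m)$ by executing its instruction on $z$, with $m$ in
the role of $1$. Unlabelled steps and marks act trivially. For $q'\ne q_0$ we
require the pair at $(q',n')$ to be the sum of the images of the pairs at all
predecessors of $(q',n')$. Splitting into residue classes of $n'$, this is a
finite set of rules. We add the rules
$$Z_{q_0}(n)=0,\qquad M_{q_0}(2n+1+n_0)=0,\qquad
M_{q_0}(2n+n_0)=M_{q_0}(n+n_0),$$
and the initial conditions $M_{q_0}(n_0)=m$ and $Z_q(0)=M_q(0)=0$ for
$q\ne q_0$.

Thus $M_{q_0}$ vanishes off $n_0$. By induction on $|n|$, every pair off the run
from $(q_0,n_0)$ is zero. At the $t$-th configuration of the run we have
$n\ge2^{e+t}$, and the pair is obtained from $(0,m)$ by executing the first $t$
steps. This proves 1 and 2.

In a realization the rules hold in the given abelian group, so the same
induction applies. Hence every $gm$ occurs among the elements
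$F_q(n)=E_1E_2y_1^nu_q$, and these commute.
\hfill$\square$

\begin{lemma}
Let $\Pi$ be a finite direct power of $\B$. There exist a finitely generated
solvable group $\Lambda\ge\Pi$ and an injective endomorphism $\phi$ of $\Lambda$
with the following properties.
\begin{enumerate}
\item The subgroup $\Delta=\phi(\Lambda)\Pi$ is the direct product
$\phi(\Lambda)\times\Pi$ and has infinite index. The word problem in $\Lambda$
and membership in $\Delta$ are decidable.
\item The group
$\Gamma=\langle\Lambda,\tau\mid{}^\tau g=\phi(g),\ g\in\Lambda\rangle$ is
finitely presented.
\end{enumerate}
\end{lemma}
{\bf Proof.}
{\it An auxiliary group.}
Let $p\mapsto\bar p$ be the retraction of $\Pi$ onto its diagonal subgroup. Its
kernel is $[\Pi,\Pi]=[[\Pi,\Pi],\Pi]$. Put
$$L_1=\Big\{(p_a)_{a\in\F_8}\in\Pi^8:\ \prod\bar p_a=1\Big\},\qquad
L=L_1\rtimes\F_8 .$$
A subgroup of a finite product of finitely presented groups that maps onto every
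pair of factors is finitely presented \cite[Theorem A]{BHMS}. So $L$ is finitely
presented. Let $f$ be the automorphism of $L$ of order $7$ given by a generator
of $\F_8^*$. We embed $\Pi$ in the fixed subgroup of $f$ by putting
$\bar p^{\,-7}$ at $a=0$ and $p$ at every $a\ne0$.

We claim that $[L,f]=L$. Since $L$ is solvable, it suffices to see that $L$ dies
in the abelianization of $L\rtimes\langle f\rangle$. This is clear for $\F_8$
and for $[\Pi,\Pi]^8$. For diagonal $s$, let $s_{aa'}$ have $s$ at $a$ and
$s^{-1}$ at $a'$. These elements are conjugate to each other, and
$s_{aa'}s_{a'a''}=s_{aa''}$, so they die too.

{\it A self-similar space.}
Let $W=\F_7[z,(1-z)^{-1},(1+z)^{-1}]$ and $T=\langle1-z,1+z\rangle\le W^*$. The
group $W\rtimes T$ is commensurable with $\B/7R$ (put $x=(z-1)/2$), so it is
finitely presented. The ring $W$ is free of rank $7$ over its subring $W^7$ of
seventh powers. Define the Cartier operator by
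$\kappa(\sum_{i<7}z^iw_i^7)=w_0$. Fix a transversal $D\ni1$ of $T^7$ in $T$.

Let $1\ne d\in D$. The forms $\kappa(w)$ and $\kappa(d^{-1}w)$ are not
proportional, because $d$ is not a seventh power. Hence
$\ker\kappa+d\ker\kappa$ has finite index in $W$, and
$\ker\kappa\cap d\ker\kappa$ is a direct summand of rank $5$. Also $1-d^{-1}$
vanishes at $z=0$ to order $1$ or $2$. So the image of
$(1-d^{-1})(\ker\kappa\cap d\ker\kappa)$ in $zW/z^7W$ has dimension at least
$3$. As $48<7^3$, some linear form $\chi:W/z^7W\to\F_7$ with $\chi(1)=0$ is
nonzero on all $48$ of these images. Note that $\chi$ is $T^7$-invariant and
vanishes on $W^7$.

On the compact space $\hat W=\mathrm{Hom}(W,\F_7)$ put
$$(t\eta)(w)=\eta(t^{-1}w),\qquad \iota\eta=\eta\circ\kappa+\chi .$$
Then $\iota$ is injective, $\iota t=t^7\iota$, and $(\iota\eta)(w^7)=\eta(w)$. By
the choice of $\chi$, the sets $d\iota\hat W$, $d\in D$, are disjoint. Let $Y$
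be a minimal nonempty closed set invariant under $T$ and $\iota$. By minimality,
$Y=\bigsqcup_dd\iota Y$. So for each $k$ the space $Y$ is partitioned into the
{\it cones of level $k$}, the sets $d_1\iota\cdots d_k\iota Y$, and $T$ permutes
them. In particular $Y$ is infinite. Its non-isolated points form a nonempty
closed invariant set, so it has no isolated points.

Let $W_j$ be the finite group of elements with poles of order at most $j$ at
$1,-1,\infty$. Then $\kappa W_j\subset W_{\lceil j/7\rceil}$. Hence for some
$j_*$ we have
\begin{equation}\label{con}
\kappa(d^{-1}W_j)\subset W_{\max(j-1,j_*)}\qquad(d\in D,\ j\ge0).
\end{equation}
Put $W_*=W_{j_*}$. Call the finitely many classes of points of $Y$ that agree on
$W_*$ {\it windows}. By (\ref{con}),
\begin{equation}\label{win}
\text{for $k\ge j$, the restriction $(d_1\iota\cdots d_k\iota\eta)|_{W_j}$
depends only on the window of $\eta$.}
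\end{equation}
So a nested sequence of cones has finite intersection. Windows are open, hence
infinite. We can therefore fix $l\ge1$ such that every window meets at least
three cones of level $l$.

{\it The group $\Lambda$.}
Let $C(Y,L)$ be the group of locally constant functions, and put
$$\Lambda=C(Y,L)\rtimes(W\rtimes T),\qquad
({}^t\alpha)(\eta)=\alpha(t^{-1}\eta),\qquad
({}^w\alpha)(\eta)=f^{\eta(w)}(\alpha(\eta)).$$
Identify $L$ with the constant functions.

We claim that the $W_j$-conjugates of $L$ generate all functions of
$\eta|_{W_j}$. The subgroup they generate is invariant under $W_j$ and $f$. Fix
one value $\eta_0$ of $\eta|_{W_j}$. For any other value $\eta_1$, choose
$w\in W_j$ with $\eta_0(w)\ne\eta_1(w)$, and replace the subgroup by its
commutator with $wf^{-\eta_1(w)}$. The result is a smaller invariant subgroup,
trivial at $\eta_1$. It still maps onto $[L,f]=L$ at $\eta_0$. Repeating this
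for every $\eta_1$ proves the claim. In particular, $\Lambda$ is finitely
generated.

Define an injective endomorphism $\phi_1$ by $\phi_1(t)=t^7$, $\phi_1(w)=w^7$,
and by letting $\phi_1(\alpha)$ equal $\alpha\circ\iota^{-1}$ on $\iota Y$ and
$1$ elsewhere. Put $\phi=\phi_1^l$. Embed $\Pi$ in $\Lambda$ as the functions
that are constant on one cone of level $l$ other than $\iota^lY$, and trivial
elsewhere. This cone is $\phi(T)$-invariant and $f$ fixes $\Pi$. So $\Pi$
commutes with $\phi(\Lambda)$ and meets it trivially. The index of $\Delta$ is
infinite, since that of $\phi(W)$ in $W$ is. By (\ref{win}), the finite set
$Y|_{W_*}$ lets us compute the restriction of any cone to any $W_j$. This gives
the decidability statements.

{\it The presentation.}
The group $\Gamma$ has index $l$ in the ascending HNN extension of $\Lambda$ by
$\phi_1$, so it suffices to present the latter. Until the end of this proof,
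$\tau$ is its stable letter. Start with finite presentations of $L$ and of
$\langle W\rtimes T,\tau\rangle$. Add the following true relations, where $g$
runs over generators of $L$.
\begin{itemize}
\item[(a)] $T$ centralizes $L$. The $W_*$-conjugates of $L$ satisfy the
relations of the finite power of $L$ that they generate in $\Lambda$.
\item[(b)] $g=\prod_d{}^{d\tau}g$, and ${}^\tau g$ is a word in the
$W$-conjugates of $L$.
\item[(c)] ${}^{w\tau}g={}^\tau(f^{\chi(w)}g)$ for $w\in\ker\kappa$.
\item[(d)] $[{}^{wd\tau}L,{}^{d'\tau}L]=1$ for $w\in W$ and $d\ne d'$ in $D$.
\end{itemize}
Finitely many of the relations (c) imply the rest, because $\ker\kappa$ is a
finitely generated $T^7$-module and $T^7$ centralizes ${}^\tau L$. By (c), the
centralizers in $W$ of ${}^{d\tau}L$ and ${}^{d'\tau}L$ together generate a
subgroup of finite index. So finitely many of the relations (d) imply the rest.

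By (b) and (c), for $w\in W$ and $g\in L$ we have
$${}^wg=\prod_d{}^{d\tau}\Big({}^{\kappa(d^{-1}w)}
\big(f^{\chi(d^{-1}w)}g\big)\Big).$$
Consider a word in the $W_j$-conjugates of $L$ that is trivial in $\Lambda$. By
(d), it equals a product over $d$ of conjugates of words representing its
restrictions to the cones $d\iota Y$. These words are also trivial in $\Lambda$.
By (\ref{con}), induction on $j$ and (a), the original word is trivial in the
presented group. So $L$, $W$, $T$ generate a copy of $\Lambda$ there. By (b),
$\tau$ conjugates this copy into itself, by $\phi_1$.
\hfill$\square$

\medskip
For $h\in\Delta$ write $h=\phi(\psi(h))\pi(h)$ with $\pi(h)\in\Pi$. Let
$\Lambda_r$ be the ball of radius $r$ in $\Lambda$. For a finite nonempty set
$\Sigma\subset\Lambda$ put
$$\|\Sigma\|=\max\{|\pi(h)|_\Pi:\ h\in\Sigma^{-1}\Sigma\cap\Delta\}.$$

\begin{lemma}
For the groups just constructed and every $c\ge2$, there is $N\ge1$ such that no
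infinite sequence of finite sets $\Sigma_k\subset\Lambda$ and elements
$s_k\in\Sigma_k$ satisfies
$$\|\Sigma_k\|\ge N,\qquad
\Sigma_{k+1}\subset\psi(s_k^{-1}\Sigma_k\cap\Delta)\,
\Lambda_{\log_2(c\|\Sigma_k\|)}.$$
\end{lemma}
{\bf Proof.}
Define the size of an element of $L$ as the largest word length of its eight
coordinates in $\Pi$. It is symmetric, subadditive and $f$-invariant. For
$g=\alpha wt\in\Lambda$, let $\ell_g(\eta)$ be the size of $\alpha(\eta)$, and
put $\nu(g)=\max\ell_g$. Let $\delta(g)$ be the least $j$ such that $\alpha$
depends only on $\eta|_{W_j}$, $w\in W_j$, and $t^{\pm1}\in W_j$. Both $\nu$ and
$\delta$ are subadditive. For $h\in\Delta$ we have
$$\ell_{\psi(h)}=\ell_h\circ\iota^l,\qquad
\delta(\psi(h))\le\lceil\delta(h)/7\rceil,\qquad |\pi(h)|_\Pi\le\nu(h),$$
and $\ell_h$ vanishes outside two cones of level $l$.

Let $r\ge1$, and let $h_0,h_1,\dots\in\Delta$ satisfy
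$h_{k+1}\in\Lambda_r\psi(h_k)\Lambda_r$. We claim that
\begin{equation}\label{des}
\nu(h_k)\le\nu(h_0)+Crk\ \text{ for all }k,\qquad
\nu(h_k)\le Cr^2\ \text{ for }k\ge\delta(h_0)+Cr .
\end{equation}
The first bound is clear. Since $\delta(h_{k+1})\le\delta(h_k)/7+Cr$, there is
an integer $j\le Cr$ with $\delta(h_k)\le j$ for all $k\ge\delta(h_0)$. For such
$k$, the function $\ell_{h_{k+j}}$ is within $Crj$ of
$\eta\mapsto\ell_{h_k}(t\iota^{lj}\eta)$, for some $t\in T$. Write
$t\iota^{lj}=d_1\iota\cdots d_{lj}\iota\,t_1$ with $t_1\in T$. By (\ref{win}),
this last function has the form $\ell_*(t_1\eta)$, where $\ell_*$ is constant on
windows. As $h_{k+j}\in\Delta$, we get $\ell_*\le Crj$ outside two cones of
level $l$. Every window meets three such cones, so $\ell_*\le Crj$ everywhere.
This proves (\ref{des}).

Suppose now that a sequence $\Sigma_k$ exists. Let $\nu_k\ge N$ be the maximum
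of $\nu$ on $\Sigma_k^{-1}\Sigma_k\cap\Delta$. Let $\delta_0$ be the maximum of
$\delta$ on this set for $k=0$. If $\nu_0,\dots,\nu_{k-1}\le M$, then every
element of $\Sigma_k^{-1}\Sigma_k\cap\Delta$ ends a chain as above with
$r=\log_2(cM)$ and $h_0\in\Sigma_0^{-1}\Sigma_0\cap\Delta$. Hence
$$\nu_k\le\max\big(Cr^2,\ \nu_0+Cr(\delta_0+Cr)\big).$$
For large $M$ the right side is at most $M$, so the integers $\nu_k$ are
bounded. Now take $M=\limsup\nu_k$, and discard initial terms so that
$\nu_k\le M$ for all $k$. Then (\ref{des}) gives $M\le C\log_2^2(cM)$. Since
$M\ge N$, this is impossible for large $N$.
\hfill$\square$

\begin{lemma}
There is a finitely presented solvable group $Q$ that acts $2$-transitively on
an infinite set, with finitely presented stabilizers.
\end{lemma}
{\bf Proof.}
Apply Lemma 5 with $\Pi=P^\times\times P^+$, a product of two copies of $P$. The
construction depends on a number $e$, to be chosen later. Let $\varphi_e$ be the
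$e$-th partial computable function.

{\it Two systems.}
The first system is written multiplicatively. It uses $P^\times$ and
$\Theta=\phi(\Lambda)\cong\Lambda$, and its letters are the generators of
$\Lambda$. Apply Lemma 4 to a fixed script that marks every element of
$\Z\Lambda$. Add an unknown $V$ and the rule $V(2n)=Z(n)$. Let $I^\times$ be the
set of generators, and put $v=u_V$.

Put $\theta=(b_1'-1)E_2v$, and let $\beta_n\in\B\le P_1^\times$ be the matrix
with $s=1$, $r=y^n$. In $\U$ the element $\theta$ corresponds to
$\eps_1'\eps_2\eps_2'$, and $\beta_n$ multiplies by $1+y_1^n\eps_1$. So, in
multiplicative notation,
\begin{equation}\label{beta}
\beta_n\theta=V(n)\cdot\theta .
\end{equation}

Treat the $gv$, $g\in\Lambda$, as independent variables over $\F_2$. Define
$\Phi_n$ as follows.
\begin{itemize}
\item $\Phi_{2n}$ is the Laurent monomial $\zeta_Z(n)v$. Every Laurent monomial
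occurs in this way.
\item Let $j\ge e$ be the code of a pair $(\Phi,k)$. Suppose that $\Phi\ne0$ is
a polynomial in the $gv$ with $|g|\le j$, and that $\varphi_e(\Phi)$ halts
within $k$ steps with the answer ``not null''. Then $\Phi_{2^j+1}=\Phi$.
\item The $e$ indices $-2^e-2i-1$, $0\le i<e$, are {\it special}. They are dealt
with below.
\item For all other odd $n$, $\Phi_n=1$.
\end{itemize}
For odd non-special $n$ we can compute even numbers $n_i$ with
$\Phi_n=\sum_i\Phi_{n_i}$.

The second system is written additively and taken modulo $2$. It uses $P^+$ and
$\Theta=\phi(\Lambda)\times P^\times$, and its letters are the generators of
$P^\times$. Apply Lemma 4 to a script that marks exactly the elements
$\beta_n-\sum_i\beta_{n_i}$, for $n$ odd and non-special. Add the rule $Z(n)=0$.
Let $I^+$ be the set of generators.

The set $I=I^\times\sqcup I^+$ does not depend on $e$. Let
$$\mathcal S=\F_2[\,gu:\ g\in\Lambda,\ u\in I\,].$$
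Assume $e\ge|I|$. For special $n$ let $\Phi_n$ be one of the variables $u\in I$,
using each of them at least once.

{\it The group.}
Let $Q_0$ be generated by $\Gamma$ and $I$, and write $\gamma u$ for
${}^\gamma u$. Impose finitely many relations saying that $P^+$ fixes
$I^\times$, that $I^\times$ realizes the first system with $m=\tau v$, and that
$V(n)=\tau\Phi_n$ for special $n$.

By Lemma 4, the group $A_0=\langle\Lambda v\rangle$ is abelian, and $\tau A_0$
consists of the elements $V(2n)=\tau\Phi_{2n}$. All $V(n)$ lie in $A_0$, so
$\tau A_0\le A_0$ and $\tau I\subset A_0$. Hence the normal closure of $I$ is
the abelian group $A=\bigcup_k\tau^{-k}A_0$, and $Q_0=A\rtimes\Gamma$.

Let $Q$ be generated by $Q_0$ and one more element $\xi$, and put
$\xi_a={}^a\xi$ for $a\in A$. Impose that $\xi^2=1$, that $\Gamma$ centralizes
$\xi$, and that the $\xi_u$, $u\in I^+$, realize the second system with
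$m=\xi_\theta$.

By Lemma 4 and (\ref{beta}), $\xi_\theta$ commutes with $\xi_{V(n)\theta}$. So
$\xi$ commutes with $\xi_a$ for $a\in\tau A_0$. Conjugating by powers of $\tau$,
we get this for all $a\in A$. Thus the normal closure $K$ of $\xi$ is abelian,
and $Q=K\rtimes Q_0$ is finitely presented and solvable.

The module $K$ is a quotient ring of $\F_2[A]$. It is the commutative
$\F_2$-algebra with invertible generators $\gamma u$ $(\gamma\in\Gamma,\ u\in I)$,
subject to the $\Gamma$-translates of a finite set $\mathcal R$ of relations.
These are the relations imposed on $I^\times$ and $I^+$ above. They involve only
the elements $gu$ $(g\in\Lambda)$ and $\tau u$. The rule $Z(n)=0$ and
(\ref{beta}) show that in $K$
\begin{equation}\label{list}
V(n)=\tau\Phi_n\qquad\text{for all }n\in\Z .
\end{equation}
We shall choose $e$ so that $K$ is infinite and $A$ maps onto $K\setminus\{0\}$.
Then $Q$ acts $2$-transitively on $Q/Q_0=K$, which proves the lemma.

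{\it Expansions.}
Let $\mathcal S'$ be obtained from $\mathcal S$ by inverting the variables and
all $g\Phi_n$. Let $\Omega^\times$ and $\Omega^+$ be the bases given by Lemma 3
for the two systems. For a ring $O$, write $O[\Omega]$ for the ring of
polynomials over $O$ in the variables $\Omega^+$ and $(\Omega^\times)^{\pm1}$.
For $h\in\Delta$ and $u\in I$ we compute an element
$[h,u]\in\mathcal S'[\Omega]$ as follows.

If $u\in I^\times$, Lemma 3 writes $hu$ as a Laurent monomial in
$\Omega^\times$, times the $\phi(\psi(h))$-translate of a Laurent monomial in
the values $F_q(n)$ of the unknowns. Replace $F_q(n)$ by $\zeta_q(n)v$, or by
$\Phi_n$ if the unknown is $V$, and translate by $\psi(h)$.

If $u\in I^+$, Lemma 3 writes $hu$ as a linear form in $\Omega^+$, plus a
translate of a sum of values $F_q(n)$. Replace these by $\zeta_q(n)\theta$. Then
expand the resulting translates of $\theta$ by the first case.

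By Lemma 4 and (\ref{list}), the homomorphism $\mathcal S'[\Omega]\to K$ given
by $gu\mapsto\tau gu$ and $\omega\mapsto\omega$ $(\omega\in\Omega^\times\cup\Omega^+)$
sends $[h,u]$ to $hu$.

The {\it support} of an expression is the set of $g\in\Lambda$ such that some
variable $gu$ of $\mathcal S$ occurs in it. Each $\Phi_n$ is supported in the
ball of radius $\log_2|n|$, and equals $1$ for $|n|<2^e$. So Lemmas 3 and 4 give
a constant $c\ge2$, independent of $e$, such that
\begin{equation}\label{sup}
\text{$[h,u]$ is supported in $\psi(h)\Lambda_{\log_2(c|\pi(h)|)}$, and has
empty support if $c|\pi(h)|<2^e$.}
\end{equation}

{\it A test for zero.}
We define recursively when $\Phi\in\mathcal S$ is {\it null}. The constant $0$
is null and $1$ is not. Let $\Phi$ have support $\Sigma\ne\emptyset$. Choose, by
a fixed procedure, representatives $s_1,\dots,s_k\in\Sigma$ of the left cosets
of $\Delta$ that meet $\Sigma$. Replace each variable $s_ihu$, $h\in\Delta$, by
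$[h,u]$ in the $i$-th factor of $\mathcal S'[\Omega]^{\otimes k}$. Clear
denominators by multiplying by inverted elements that occur.

The coefficients of the monomials in the $\Omega$-variables now lie in
$O_1\otimes\dots\otimes O_k$, where $O_i\subset\mathcal S$ is the finite
$\F_2$-space spanned by the monomials occurring in the $i$-th factor. Test every
element of every $O_i$, and let $O_i^0$ be the span of the null ones. Declare
$\Phi$ null if all the coefficients vanish in $\bigotimes_iO_i/O_i^0$.

Let $N$ be given by Lemma 6 for the constant $c$, and assume $2^e>cN$. If
$\|\Sigma\|<N$, then by (\ref{sup}) only constants are tested next. Hence an
infinite branch of the recursion would give a sequence of supports forbidden by
Lemma 6. The recursion is finitely branching, so it terminates.

The test is computable from $e$. By Kleene's recursion theorem \cite{Ro}, there
are arbitrarily large $e$ for which $\varphi_e$ is this very test on polynomials
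in the variables $gv$. Fix such an $e$, large enough for the assumptions made
above.

By induction along the recursion, a null polynomial vanishes in $K$. Indeed, the
$i$-th factor maps to $K$ by the homomorphism above followed by $s_i$. This map
kills $O_i^0$ and sends the denominators to units. On the other hand, a
polynomial in the $gv$ that is not null equals some $\Phi_n$. By (\ref{list}),
it lies in the image of $A$. Every element of $K$ is such a polynomial, up to a
factor from $A$ and a power of $\tau$. So every nonzero element of $K$ lies in
the image of $A$.

{\it The ring $K$ is infinite.}
We construct purely transcendental fields $K_n$ over $\F_2$ with
$\Lambda$-actions, nonzero elements $u^{(n)}\in K_n$ for $u\in I$, and
embeddings $\sigma:K_{n-1}\to K_n$ with $\sigma g=\phi(g)\sigma$, such that:
\begin{itemize}
\item[(i)] for $n\ge1$, the relations $\mathcal R$ hold in $K_n$ when $u$ and
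$\tau u$ are read as $u^{(n)}$ and $\sigma u^{(n-1)}$;
\item[(ii)] every polynomial that vanishes at $(u^{(n)})$ is null.
\end{itemize}
Let $K_0$ be the fraction field of $\mathcal S$. Given $K_{n-1}$, let $\Delta$
act on it through $\psi$. By (ii) and the choice of $e$, all the values
$\Phi_j(u^{(n-1)})$ are nonzero. So the first system has a solution in
$K_{n-1}^*$ with $m=v^{(n-1)}$ and $V(j)=\Phi_j(u^{(n-1)})$.

This solution is a homomorphism $\mathcal Z\to K_{n-1}^*$. Push $\M$ out along
it. We get a module $K_{n-1}^*\oplus\bar\M$, and hence an action of $\Delta$ on
the Laurent polynomial ring over $K_{n-1}$ in $\Omega^\times$, with $P^+$ acting
trivially. In this ring, by (\ref{beta}), every marked value of the second
script annihilates $\theta$. So the second system, including the rule $Z(n)=0$,
has a solution there with $m=\theta$. Pushing out again extends the action of
$\Delta$ to $K_{n-1}[\Omega]$.

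Now take one copy of $K_{n-1}[\Omega]$ for each coset in $\Lambda/\Delta$. Their
tensor product over $\F_2$ carries the induced action of $\Lambda$, and it is a
localization of a polynomial ring. Let $K_n$ be its fraction field. Let
$u^{(n)}$ be the variable $u$ in the copy of the trivial coset, and let $\sigma$
be the inclusion into that copy. Then (i) holds.

Moreover, $hu^{(n)}$ is the value of $[h,u]$ at $(u^{(n-1)})$. So if $\Phi$
vanishes at $(u^{(n)})$, the coefficients computed in the test vanish in
$K_{n-1}^{\otimes k}$. By (ii) for $n-1$, the kernel of $O_i\to K_{n-1}$ lies in
$O_i^0$. Hence $\Phi$ is null, which proves (ii).

Suppose that $\Phi\in\mathcal S$ vanishes in $K$. This follows from finitely
many translates of $\mathcal R$. After we apply some power $\tau^k$, all the
elements of $\Gamma$ involved have the form $g\tau^j$ with $g\in\Lambda$ and
$j\ge0$. For large $n$, the substitution
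$$g\tau^ju\mapsto g\,\sigma^j(u^{(n-j)})\in K_n$$
respects these translates, by (i). So $\Phi$ vanishes at $(u^{(n-k)})$. But in
every $K_n$ the elements $gv^{(n)}$, for $g$ in distinct cosets of $\Delta$, are
distinct. So the elements $gv$ are distinct in $K$. Since $\Delta$ has infinite
index, $K$ is infinite.
\hfill$\square$

\begin{proposition}
\begin{enumerate}
\item Some finitely presented solvable group $G$ is quasi-isometric to a
finitely presented group $H$ that is not virtually solvable.
\item Some torsion-free finitely presented solvable group $G$ is quasi-isometric
to a finitely presented solvable group $H$ that is not virtually torsion-free.
\end{enumerate}
\end{proposition}
{\bf Proof.}
1. Let $Q$ act on $X$ as in Lemma 7. Put
$$G=(\Z/60)\wr_XQ,\qquad H=\mathrm{Alt}(5)\wr_XQ .$$
By Lemma 1 these groups are finitely presented and quasi-isometric, and $G$ is
solvable. A normal subgroup of finite index in $H$ meets the infinite direct sum
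$\bigoplus_X\mathrm{Alt}(5)$ in a nontrivial normal subgroup. It therefore
contains a copy of $\mathrm{Alt}(5)$, and is not solvable.

2. Take $\Theta=1$ and the system with one unknown $F$ and the rules
$F(2n+1)=0$, $F(2n)=F(n)$. By Lemma 3, $\mathcal Z$ is infinite cyclic and
generated by $F(0)$, while $F(n)=0$ for $n\ne0$. Put
$$G=(\M/\mathcal Z)\rtimes P,\qquad H=(\M/2\mathcal Z)\rtimes P .$$
Both groups are solvable, and finitely presented by Lemma 2. The group $G$ is
torsion-free by Lemma 3. It is the quotient of $H$ by a subgroup of order two,
so the two groups are quasi-isometric. In a finite quotient of $H$ some power
$y_1^n$, $n\ge1$, is trivial, so $F(0)$ has the same image as $F(n)=0$. Hence
every subgroup of finite index in $H$ contains the involution $F(0)$.
\hfill$\square$

\begin{rem}
In part 1 the groups $G$ and $H$ have isomorphic Cayley graphs, and $G$ has
derived length at most $9$.
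\end{rem}
{\bf Proof.}
The first statement is part of Lemma 1. The derived lengths of $L$, $\Lambda$,
$\Gamma$, $Q_0$ and $Q$ are at most $3$, $5$, $6$, $7$ and $8$.
\hfill$\square$

\medskip
We have not tried to minimize the derived length. We do not know whether part 1
holds for groups of type $F_3$. Our group $H$ is elementary amenable, so nothing
here decides whether elementary amenability is geometric.

\end{document}
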